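\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\BBB}{\mathcal{B}}
\newcommand{\HHH}{\mathcal{H}}
\newcommand{\CCC}{\mathcal{C}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}
\numberwithin{equation}{section}

\title[Blow-up set for supercritical NLS]{The size of the blow-up set for
mass-supercritical nonlinear Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study finite time blow-up for the focusing NLS equation on $\RR^d$,
$d\geq 2$, with critical Sobolev index $0<s\leq 1/2$ and arbitrary $H^1$
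data. For $s<1/4$ we prove that \emph{every} blow-up solution remains regular
up to the blow-up time outside a compact set of box dimension at most
$2s/(1-2s)$. For $s<d/(2d+2)$, the mass of every blow-up solution converges to
the mass of an $L^2$ profile plus a measure carried by a set of Hausdorff
dimension at most $2s/(1-2s)$. For all $s\leq 1/2$, in particular for the 3d
cubic equation, either the blow-up set has zero $2s$-dimensional Hausdorff
measure, or finite time blow-up persists under all small $H^1$ perturbations.
The proofs combine a local regularity criterion, which holds in spite of the
infinite speed of propagation, with a universal upper bound on the blow-up
rate, which is optimal in dimension two.
\end{abstract}

\maketitle

\section{Introduction}

We consider the focusing nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{CP}
\left\{
\begin{gathered}
i\partial_t u+\Delta u+|u|^{p-1}u=0,\quad (x,t)\in\RR^d\times[0,T),\\
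u(0)=u_0\in H^1(\RR^d),
\end{gathered}\right.
\end{equation}
where $[0,T)$ is the maximal forward interval of existence. The mass and the
energy
$$
M[u]=\int|u|^2,\qquad
E[u]=\frac12\int|\nabla u|^2-\frac1{p+1}\int|u|^{p+1}
$$
are conserved. The scaling $u\mapsto\lambda^{2/(p-1)}u(\lambda x,\lambda^2t)$
preserves the equation and the $\dot H^s$ norm, where $s$ is the critical
index. Throughout the paper we assume
$$
d\geq2,\qquad s:=\frac d2-\frac2{p-1}\in\Big(0,\frac12\Big].
$$
The 3d cubic equation has $s=1/2$. If $T<\infty$, then
$\|\nabla u(t)\|_2\to\infty$ as $t\to T$, and we say that $u$ blows up at
time $T$.

At and below the ground state threshold, much is known about \emph{which}
solutions blow up. For the 3d cubic equation the dichotomy below the threshold
is proved in \cite{HR08,DHR}, and the threshold solutions are classified by
Duyckaerts and Roudenko \cite{DR}. The blow-up statements in these works need
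radial symmetry or finite variance. Below the threshold this restriction was
recently removed by Yang \cite{Ya}, and by Liu and Yang \cite{LY} for all
$0<s\leq1/2$. These arguments are by contradiction and do not describe the
singularity. Duyckaerts and Roudenko point this out for their special solution
$Q^+$, about whose blow-up they can assert only what holds for every blow-up
solution. The purpose of this paper is to find out what does hold for every
blow-up solution: where it becomes singular, and where its mass goes.

In the mass-critical case $s=0$ these questions are the object of a conjecture
of Merle and Rapha\"el \cite{MR05}, recently proved by Zhang \cite{Zh} after
work of Kwak and Kwon \cite{KK} on radial solutions. There, the solution is
regular outside finitely many points, each of which absorbs at least the mass
of the ground state.

For $s>0$ a singularity need not carry any mass, so this way of counting is
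lost. The known examples are also more varied. There are self-similar
solutions, which blow up at a point with no concentration of mass
\cite{MRS10}, and solutions whose mass lies on a sphere contracting to a point
\cite{MRS14,HPR}. For $s=1/2$ there are solutions which blow up on a circle,
both for the 2d quintic equation \cite{Ra} and for the 3d cubic equation
\cite{HR11,Zw}. For general radial data, Merle and Rapha\"el \cite{MR08} proved
that the critical norm blows up, and Merle, Rapha\"el and Szeftel \cite{MRS14}
found the sharp upper bound on the blow-up rate. Without symmetry we know of no
earlier bound on the size of the blow-up set, for any $s>0$.

To define this set, let
\begin{equation}\label{E:X}
r=p+1,\qquad \frac2a+\frac dr=\frac2{p-1},\qquad
\|u\|_{X(I,\Omega)}=\|u\|_{L^a(I;L^r(\Omega))}.
\end{equation}
This norm is scale invariant, and it is $L^8_tL^4_x$ for the 3d cubic equation.
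If $u$ blows up at time $T$, then $\|u\|_{X([0,T),\RR^d)}=\infty$. The
\emph{blow-up set} is the closed set
$$
\SSS=\big\{x\in\RR^d:\ \|u\|_{X([0,T),B(x,R))}=\infty
\text{ for all }R>0\big\}.
$$
We say that $u$ has the \emph{mass decomposition} $(u^*,\nu)$ if $u^*\in L^2$,
$\nu$ is a finite nonnegative measure and, as $t\to T$,
$$
u(t)\rightharpoonup u^*\ \text{ in }L^2,\qquad
|u(t)|^2dx\rightharpoonup|u^*|^2dx+\nu,
$$
where measures are tested against bounded continuous functions. Our main
result makes no assumption on the symmetry, the size, the decay or the blow-up
rate of the solution.

\begin{theo}\label{T:main}
Assume $s<\frac{d}{2(d+1)}$, and let $u$ be a solution of \eqref{CP} which
blows up at time $T$.
\begin{enumerate}
\item\label{I:mass}
The solution has a mass decomposition $(u^*,\nu)$, and $\nu$ is carried by a
Borel set of Hausdorff dimension at most $\frac{2s}{1-2s}<d$.
\item\label{I:reg}
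If $s<\frac14$, then $\SSS$ is nonempty and compact, and for $0<R\leq1$ it can
be covered by $CR^{-\frac{2s}{1-2s}}$ balls of radius $R$. For every open set
$O\supset\SSS$,
\begin{equation}\label{E:outside}
\|u\|_{X([0,T),\RR^d\setminus O)}<\infty,\qquad
\lim_{t\to T}\|u(t)-u^*\|_{L^2(\RR^d\setminus O)}=0.
\end{equation}
\end{enumerate}
\end{theo}

In terms of $p$, part \eqref{I:mass} covers
$1+\frac4d<p<1+\frac{4(d+1)}{d^2}$, and part \eqref{I:reg} covers
$1+\frac4d<p<1+\frac8{2d-1}$. In the second range $\SSS$ has dimension less
than one, so it is totally disconnected. No solution blows up on a curve, on a
surface, on an open set, or at spatial infinity.

The next result holds on the whole range of exponents, including the 3d cubic
equation. We denote by $\HHH^\gamma$ the Hausdorff measure.

\begin{theo}\label{T:dichotomy}
Let $u$ be a solution of \eqref{CP} which blows up at time $T$.
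\begin{enumerate}
\item\label{I:weak}
If $\int_0^T\|\nabla u\|_2^2\,dt<\infty$, then $\SSS$ is nonempty and compact,
$\HHH^{2s}(\SSS)=0$, $u(t)$ converges in $L^2(\RR^d)$, and \eqref{E:outside}
holds. If $u$ blows up at the self-similar rate, that is, if
$\|\nabla u(t)\|_2\leq C(T-t)^{-\frac{1-s}2}$, then $\SSS$ is finite.
\item\label{I:strong}
If $\int_0^T\|\nabla u\|_2^2\,dt=\infty$, then all data close to $u_0$ in $H^1$
blow up in finite time, and the blow-up time is continuous at $u_0$.
\end{enumerate}
\end{theo}

In particular, a blow-up solution whose data lie on the boundary of the set of
global solutions is always described by \eqref{I:weak}.

Theorem \ref{T:main} is the combination of the following two statements. The
first one bounds the blow-up rate.

\begin{theo}\label{T:rate}
Assume $s<1/2$. Every solution of \eqref{CP} which blows up at time $T$
satisfies, with $\beta=\frac1{2(1-s)}$,
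\begin{equation}\label{E:H}
\forall t\in[0,T),\quad
\int_t^T(T-t')\|\nabla u(t')\|_2^2\,dt'\leq C(T-t)^{2-2\beta}.
\end{equation}
\end{theo}

For $d=2$ this is the bound obtained for radial solutions in \cite{MRS14}, and
the collapsing rings constructed there show that it is optimal. For $d\geq3$
the radial bound of \cite{MRS14} is stronger than \eqref{E:H}.

The second statement converts a rate into a dimension. Note that \eqref{E:H} is
an averaged form of $\|\nabla u(t)\|_2\leq C(T-t)^{-\beta}$. Let
$$
D(\beta)=4\beta+2s-2\quad\text{if }\tfrac{1-s}2\leq\beta\leq\tfrac12,\qquad
D(\beta)=\frac{2s\beta}{1-\beta}\quad\text{if }\tfrac12\leq\beta<1.
$$

\begin{theo}\label{T:dimension}
Let $u$ be a solution of \eqref{CP} which blows up at time $T$ and satisfies
\eqref{E:H} for some $\beta\in[\frac{1-s}2,1)$.
\begin{enumerate}
\item\label{I:Dd}
If $D(\beta)<d$, then $u$ has a mass decomposition $(u^*,\nu)$, and $\nu$ is
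carried by a Borel set of Hausdorff dimension at most $D(\beta)$.
\item\label{I:D1}
If $D(\beta)<1$, then $\SSS$ is nonempty and compact, it can be covered by
$CR^{-D(\beta)}$ balls of radius $R$ for $0<R\leq1$, and \eqref{E:outside}
holds.
\end{enumerate}
\end{theo}

Since $D\big(\frac1{2(1-s)}\big)=\frac{2s}{1-2s}$, Theorems \ref{T:rate} and
\ref{T:dimension} imply Theorem \ref{T:main}.

\begin{remark*}
The solutions of \cite{Ra,HR11,Zw} concentrate mass on a circle and satisfy
$\|\nabla u(t)\|_2^2\approx\log|\log(T-t)|/(T-t)$. Thus, for $s=1/2$, the value
$D(1/2)=1$ is optimal, and the exponent $2$ in the hypothesis of Theorem
\ref{T:dichotomy}\eqref{I:weak} cannot be lowered.
\end{remark*}

\begin{remark*}
Our results fall short of a complete answer in two ways. First, Theorem
\ref{T:main} does not include the 3d cubic equation. For that equation we bound
the blow-up set only in case \eqref{I:weak} of Theorem \ref{T:dichotomy}, and
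the dimension of $\nu$ only under \eqref{E:H} with $\beta<3/4$. Second, scaling
suggests the dimension $2s$, and we do not know whether $\frac{2s}{1-2s}$ can
be replaced by $2s$ in Theorem \ref{T:main}.
\end{remark*}

Our general plan, a local smallness criterion followed by a covering argument,
is that of Scheffer \cite{Sc} and Caffarelli, Kohn and Nirenberg \cite{CKN} for
the Navier--Stokes equations. For NLS there is no parabolic regularization, and
a singularity may send waves of large critical norm to any distance before time
$T$. However, a wave which crosses a ball of radius $R$ contributes about $R$
times the square of its $\dot H^s$ norm to $\int\|u\|^2_{\dot H^{s+1/2}}dt$.
The local smoothing effect makes this precise. It has been used to control
solutions away from the singular set in \cite{MR05,Ra,HR11,Zh}, and \cite{Zh}
also contains an absorption argument on nested regions, based on the smallness
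of the local mass.

When $s>0$, small mass gives no control. A localized estimate bounds the
solution on a ball in terms of its critical norm on a larger ball, about which
nothing is known. We close the estimate by choosing a sphere near which the
time-integrated density is small \emph{at every scale}. We then estimate the
solution simultaneously on all the Whitney balls inside this sphere. The
outcome is Proposition \ref{P:eps}, the main new tool of the paper.

Theorem \ref{T:rate} and Theorem \ref{T:dichotomy}\eqref{I:strong} are short
consequences of the mass-adapted virial multiplier of \cite{Ya,LY}. What we add
to their method is to let the density level in the multiplier tend to infinity
as $t\to T$.

The paper is organized as follows. Section \ref{S:prelim} collects linear
estimates and standard facts. Section \ref{S:rate} contains the virial
argument. The regularity criterion is proved in Section \ref{S:eps}. It is
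applied to the blow-up set in Section \ref{S:set} and to the concentration of
mass in Section \ref{S:mass}. The Appendix contains the proof of a linear
estimate.

\subsection*{Notation}
We write $\|\cdot\|_m$ for the norm of $L^m(\RR^d)$, and
$K(t)=\|\nabla u(t)\|_2^2$. Balls are open, and $\lambda B$ is the ball with
the same center as $B$ and $\lambda$ times its radius. We denote by $\BBB_R$
the family of balls of radius $R$ centered on $Rd^{-1/2}\ZZ^d$. These balls
cover $\RR^d$, and the balls $6B$, $B\in\BBB_R$, have bounded overlap. We write
$A\lesssim A'$ for $A\leq CA'$. In Lemma \ref{L:linear}, Proposition
\ref{P:virial} and Section \ref{S:eps}, constants depend only on $d$ and $p$.
Elsewhere they may also depend on the solution and on $\beta$.

\section{Preliminaries}\label{S:prelim}

\subsection{The Cauchy problem}
We refer to \cite{Ca} for the facts in this subsection. Let $(q,r)$ be the
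admissible pair with $r=p+1$, so that $\frac2q=\frac d2-\frac dr$. Then
\begin{equation}\label{E:exponents}
2<q<a<\infty,\qquad \frac{p-1}a+\frac2q=1.
\end{equation}
By H\"older's inequality, for any cutoff function $\chi$,
\begin{equation}\label{E:holder}
\big\|\chi|u|^{p-1}u\big\|_{L^{q'}(I;L^{r'})}
\leq\|u\|^{p-1}_{X(I,\{\chi\neq0\})}\,\|\chi u\|_{L^q(I;L^r)}.
\end{equation}
The analogous bound for $\nabla(|u|^{p-1}u)$ and the Strichartz estimates show
that $u$ is bounded in $H^1$ on any interval where its $X$ norm is finite. This
is why $\|u\|_{X([0,T),\RR^d)}=\infty$ when $T<\infty$.

If $u_{0,n}\to u_0$ in $H^1$, then the existence times satisfy
$\liminf T_n\geq T$, and $u_n\to u$ in $C([0,T'];H^1)$ for every $T'<T$.
Finally, by conservation of energy,
\begin{equation}\label{E:potential}
\|u(t)\|_r^r\lesssim1+K(t).
\end{equation}

\subsection{A linear estimate}
The following lemma combines Strichartz and local smoothing estimates. It is
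proved in Appendix \ref{A:linear}.

\begin{lemma}\label{L:linear}
Let $I=[t_0,t_1]$, and let $z$ solve $i\partial_tz+\Delta z=f+g$ on $I$, where
$f(t)$ is supported in $B(0,2)$. Then, uniformly in $I$,
$$
\|z\|_{X(I,\RR^d)}\lesssim\|z(t_0)\|_{\dot H^s}
+\|f\|_{L^2(I;H^{s-1/2})}+\|g\|_{L^{a/p}(I;L^{r'})}.
$$
\end{lemma}

\subsection{Transport of mass}
Let $w$ be an $H^1$ solution of \eqref{CP} or of the free equation, and let
$\phi$ be real, bounded and Lipschitz. The identity
$\partial_t|w|^2=-2\dive\im(\bar w\nabla w)$ gives, for $t<t'$,
\begin{equation}\label{E:transport}
\Big|\|\phi w(t')\|_2-\|\phi w(t)\|_2\Big|
\leq2\|\nabla\phi\|_\infty\int_t^{t'}\|\nabla w\|_2 .
\end{equation}

\begin{lemma}\label{L:measure}
If $\int_0^T\|\nabla u\|_2\,dt<\infty$, then the measures $|u(t)|^2dx$ are
tight and converge, as $t\to T$, to a finite measure $\mu$. If moreover
$u(t)\rightharpoonup u^*$ in $L^2$, then $\nu=\mu-|u^*|^2dx$ is nonnegative.
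\end{lemma}

\begin{proof}
Tightness follows from \eqref{E:transport} with $\phi$ a cutoff to
$\{|x|>R\}$, since then $\|\nabla\phi\|_\infty\lesssim1/R$. By
\eqref{E:transport}, $\int\phi^2|u(t)|^2$ has a limit for every bounded
Lipschitz $\phi$, which gives the convergence. The last assertion is the weak
lower semicontinuity of $\|\phi\,\cdot\,\|_2$.
\end{proof}

\section{Upper bound on the blow-up rate}\label{S:rate}

\subsection{The multiplier of Yang and Liu--Yang}
Let $m\not\equiv0$ be a nonnegative function on $\RR$ with $\sqrt m\in H^1$.
Put $M=\int m$ and $F(z)=\int_{-\infty}^zm$. For $\vartheta>0$, let
$g_\vartheta$ be the point nearest to $F/\vartheta$, for the $L^2$ distance, in
the closed convex set
$$
\CCC_\vartheta=\{v\in F/\vartheta+L^2(\RR):\ v'\leq1\}.
$$
Given $\theta>0$ and $L>1$, let
$$
G=\frac1L\int_{\theta e^{-L}}^{\theta}g_\vartheta\,\frac{d\vartheta}\vartheta,
\qquad h=G'.
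$$

\begin{lemma}[{\cite[Section 2]{Ya}, \cite[Lemmas 2.1--2.3]{LY}}]\label{L:Yang}
We have $0\leq G\leq e^LM/\theta$, $h\in H^1(\RR)$, $0\leq h\leq1$, and $h=1$
on $\{m\geq\theta\}$. Moreover, for an absolute constant $C_1$,
$$
\int|h'm'|\leq\frac{C_1}L\int\big|(\sqrt m)'\big|^2.
$$
\end{lemma}

\subsection{A virial inequality}
The computation below is that of \cite{Ya,LY}. We repeat it because we need the
dependence on $\theta$, and because we make no assumption on the energy.

\begin{prop}\label{P:virial}
Let $u$ be a solution of \eqref{CP}, and let $\phi$ be a Lipschitz function
with compact support in $(0,T)$. If $s<1/2$, then for all $\theta>0$,
\begin{equation}\label{E:virial}
\int\phi^2K\,dt\lesssim
\Big(|E[u]|+M[u]\,\theta^{\frac2{1-2s}}\Big)\int\phi^2\,dt
+\frac{M[u]^3}{\theta^2}\int(\phi')^2\,dt.
\end{equation}
If $s=1/2$, then \eqref{E:virial} holds for some $\theta=\theta(d)>0$, with the
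term $M[u]\theta^{2/(1-2s)}$ omitted.
\end{prop}

\begin{proof}
We may assume $u\neq0$. Write $M=M[u]$ and $\alpha=p-1$.

\medskip
\noindent\emph{Step 1. One direction.}
Fix $k\in\{1,\dots,d\}$, write $x=(z,y)$ with $z=x_k$, and let
$$
m(z,t)=\int|u|^2dy,\qquad j(z,t)=\im\int\bar u\,\partial_zu\,dy.
$$
Then $\|\partial_z\sqrt m\|_{L^2(\RR)}\leq\|\partial_zu\|_2$. Since
$H^1(\RR^d)\subset L^\infty_zL^2_y$, we have $j\in C([0,T);L^1\cap L^2(\RR))$.
Define $F(t)$, $G(t)$ and $h(t)$ from $m(t)$ as above. The continuity equation
gives
\begin{equation}\label{E:Ft}
F(t')-F(t)=-2\int_t^{t'}j\quad\text{in }L^2(\RR),
\end{equation}
so the sets $\CCC_\vartheta$ do not depend on $t$. The projection on a closed
convex set is $1$-Lipschitz and monotone. Therefore
\begin{equation}\label{E:monotone}
\|G(t')-G(t)\|_{L^2}\leq\frac{e^L}\theta\|F(t')-F(t)\|_{L^2},\qquad
\int\big(G(t')-G(t)\big)\big(F(t')-F(t)\big)\geq0.
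\end{equation}

The function $J_k(t)=\int G(t)j(t)\,dz$ is thus continuous, and for $\eps>0$,
$$
J_k(t+\eps)-J_k(t)=\int\big(G(t+\eps)-G(t)\big)j(t+\eps)
+\int G(t)\big(j(t+\eps)-j(t)\big).
$$
By \eqref{E:Ft}, $j(t+\eps)=-\frac1{2\eps}(F(t+\eps)-F(t))+o(1)$ in $L^2$. By
\eqref{E:monotone}, the first integral is therefore at most $o(\eps)$. To the
second integral we apply the usual virial identity with the fixed multiplier
$G(t)$. This identity extends by mollification to multipliers with
$G,h\in L^\infty$ and $h'\in L^2$. We obtain the following bound on the upper
right Dini derivative:
\begin{equation}\label{E:Jk}
D^+J_k\leq2\int h|\partial_zu|^2dx-\frac\alpha r\int h|u|^rdx
+\frac12\int\partial_zh\,\partial_zm\,dz.
\end{equation}

Let $b=(d-1)\alpha/4$, so that $1-b=\alpha(1-2s)/4\geq0$. The
Gagliardo--Nirenberg inequality in $y$ and H\"older's inequality in $z$ give
\begin{equation}\label{E:slice}
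\int_{\{m<\theta\}}|u|^rdx
\lesssim\int_{\{m<\theta\}}m^{\frac r2-b}\Big(\int|\nabla_yu|^2dy\Big)^bdz
\leq\theta^{\frac\alpha2}M^{1-b}K^b.
\end{equation}

\medskip
\noindent\emph{Step 2. End of the proof.}
Let $J=J_1+\dots+J_d$. We have
$2K-\frac{d\alpha}r\|u\|_r^r=d\alpha E[u]-s\alpha K$. Hence \eqref{E:Jk},
\eqref{E:slice} and Lemma \ref{L:Yang} yield
$$
D^+J\leq d\alpha E[u]-s\alpha K+\frac{C_1}{2L}K
+C\theta^{\frac\alpha2}M^{1-b}K^b.
$$
Fix $L>1$ such that $C_1/(2L)\leq s\alpha/4$. If $s<1/2$, Young's inequality
bounds the last term by $\frac{s\alpha}4K+CM\theta^{2/(1-2s)}$. If $s=1/2$,
then $b=1$, and we fix $\theta$ so small that this term is at most
$\frac{s\alpha}4K$. Since $J$ and $K$ are continuous, we get, in the sense of
distributions,
$$
\frac{s\alpha}2K\leq-J'+d\alpha E[u]+CM\theta^{\frac2{1-2s}},
$$
without the last term when $s=1/2$. Multiply by $\phi^2$ and integrate by
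parts. Since $|J|\lesssim M^{3/2}\theta^{-1}K^{1/2}$,
$$
2\int|\phi\phi'J|\leq\frac{s\alpha}4\int\phi^2K
+\frac{CM^3}{\theta^2}\int(\phi')^2,
$$
and \eqref{E:virial} follows.
\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Theorem \ref{T:rate}]
Let $0<\tau<\min(1,T/3)$. Take $0\leq\phi\leq1$ equal to $1$ on
$[T-2\tau,T-\tau]$, supported in $[T-3\tau,T-\tau/2]$, and such that
$|\phi'|\leq2/\tau$. By \eqref{E:virial},
$$
\int_{T-2\tau}^{T-\tau}K\lesssim\tau+\tau\,\theta^{\frac2{1-2s}}
+\frac1{\tau\theta^2}.
$$
Choose $\theta=\tau^{\beta-1}$, with $\beta=\frac1{2(1-s)}$. Then
$1-\beta=(1-2s)\beta$, so the last two terms are both equal to
$\tau^{1-2\beta}$. Multiplying by $\tau$ and summing over dyadic values of
$\tau$, we get \eqref{E:H}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:dichotomy}\eqref{I:strong}]
Let $u_{0,n}\to u_0$ in $H^1$. We know that $\liminf T_n\geq T$. Suppose that
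$T_n\geq T+\eps$ along a subsequence, for some $\eps>0$. Apply Proposition
\ref{P:virial} to $u_n$, with a fixed $\theta$ and a fixed $\phi$ supported in
$(0,T+\eps)$ and equal to $1$ on $[T/2,T]$. We find that
$\int_{T/2}^T\|\nabla u_n\|_2^2\,dt$ is bounded. By Fatou's lemma
$\int_{T/2}^TK<\infty$, a contradiction. Hence $T_n\to T$.
\end{proof}

\section{A local regularity criterion}\label{S:eps}

Let $I\subset[0,T)$ be an interval containing its left endpoint $t_0$, and let
$B$ be a ball of radius $R$. Given a number $N_0\geq1/R$ and a measurable
function $N:I\to[1/R,\infty)$, define
\begin{multline}\label{E:Gamma}
\Gamma(I,B)=\int_{3B}\Big(N_0^{2s}|u(t_0)|^2
+N_0^{2s-2}|\nabla u(t_0)|^2\Big)dx\\
+\frac1R\int_I\int_{3B}\Big(N(t)^{2s+1}|u|^2
+N(t)^{2s-1}|\nabla u|^2\Big)dx\,dt.
\end{multline}
The parameters $N_0$ and $N(t)$ are frequencies, which we shall choose in each
application. If they are rescaled as such, $\Gamma$ is invariant under the
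scaling of \eqref{CP}.

\begin{prop}\label{P:eps}
There exists $\eta_0=\eta_0(d,p)>0$ such that, for every solution of \eqref{CP}
and all $I,B,N_0,N$ as above,
$$
\Gamma(I,B)\leq\eta_0\Longrightarrow\|u\|^2_{X(I,B)}\lesssim\Gamma(I,B).
$$
\end{prop}

Nothing is assumed about $u$ outside $3B$, or about the length of $I$.

\begin{proof}
By scaling and translation we may assume $B=B(0,1)$. By monotone convergence we
may assume that $I=[t_0,t_1]$ is compact. Write $\Gamma=\Gamma(I,B)$. We may
assume $\Gamma>0$, since otherwise $u=0$ on $3B\times I$. We shall use the
elementary inequalities, valid for $A,A'\geq0$ and $N>0$,
\begin{equation}\label{E:young}
\begin{aligned}
A^{2-2s}A'^{\,2s}&\leq N^{2s}A^2+N^{2s-2}A'^{\,2},\\
A^{1-2s}A'^{\,1+2s}&\leq N^{2s+1}A^2+N^{2s-1}A'^{\,2}.
\end{aligned}
\end{equation}

\medskip
\noindent\emph{Step 1. Choice of a sphere.}
Define a measure on $B(0,3)$, of total mass at most $\Gamma$, by
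$$
\kappa(\Omega)=\int_I\int_\Omega\Big(N^{2s+1}|u|^2
+N^{2s-1}|\nabla u|^2\Big)dx\,dt.
$$
Let $\rho$ be a minimum point on $[0,3]$ of the continuous function
$\lambda\mapsto\kappa(B(0,\lambda))-\Gamma\lambda$. This function is at most
$-2\Gamma$ at $\lambda=3$, and it is greater than $-2\Gamma$ for $\lambda<2$.
Hence $2\leq\rho\leq3$, and by minimality
\begin{equation}\label{E:sphere}
\forall\ell>0,\quad\kappa\big(\{\rho-\ell\leq|y|<\rho\}\big)\leq\Gamma\ell.
\end{equation}

For $|x|<\rho$, let
$$
\delta(x)=\tfrac14(\rho-|x|),\qquad B_x=B(x,\delta(x)).
$$
We have $2B_x\subset\{\rho-6\delta(x)<|y|<\rho\}$, so that by \eqref{E:sphere}
\begin{equation}\label{E:whitney}
\kappa(2B_x)\leq6\,\Gamma\,\delta(x).
\end{equation}
Consider
$$
A(t)=\sup_{|x|<\rho}\|u\|_{X([t_0,t],B_x)}.
$$
For $t<t'$ we have $0\leq A(t')-A(t)\leq\|u\|_{X([t,t'],\RR^d)}$, and
$u\in C(I;L^r)$. Thus $A$ is finite and continuous, and $A(t_0)=0$. If
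$y\in2B_x$, then $\delta(y)>\delta(x)/2$. Hence $2B_x$ is covered by a bounded
number of balls $B_y$, and
\begin{equation}\label{E:double}
\|u\|_{X([t_0,t],2B_x)}\lesssim A(t).
\end{equation}
In Steps 2 and 3 we fix $t\in I$ and write $I'=[t_0,t]$ and
$\Theta=\Gamma^{1/2}+A(t)^p$.

\medskip
\noindent\emph{Step 2. Oscillation on a ball $B_x$.}
Fix $\chi_0\in C_c^\infty(B(0,2))$ with $0\leq\chi_0\leq1$ and $\chi_0=1$ on
$B(0,1)$. For $|x|<\rho$, let $\chi(y)=\chi_0\big((y-x)/\delta(x)\big)$, and
denote by $\langle w\rangle_x=\int\chi w\big/\int\chi$ the corresponding mean
value. We claim that
\begin{multline}\label{E:osc}
\|u-\langle u\rangle_x\|_{X(I',B_x)}
\lesssim\|u(t_0)\|_{L^2(2B_x)}^{1-s}\|\nabla u(t_0)\|_{L^2(2B_x)}^{s}\\
+\Big(\frac1{\delta(x)}\int_{I'}\|u\|_{L^2(2B_x)}^{1-2s}
\|\nabla u\|_{L^2(2B_x)}^{1+2s}\,dt'\Big)^{1/2}+\|u\|_{X(I',2B_x)}^p.
\end{multline}
Each term is scale invariant, so to prove \eqref{E:osc} we may assume that
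$B_x$ is the unit ball. Let $v=u-\langle u\rangle_x$ and $z=\chi v$. Averaging
the equation gives
$i\partial_t\langle u\rangle_x
=-\langle\Delta u\rangle_x-\langle|u|^{p-1}u\rangle_x$. Therefore
$i\partial_tz+\Delta z=f+g$, where
$$
f=[\Delta,\chi]v+\chi\,\frac{\int v\,\Delta\chi}{\int\chi},\qquad
g=-\chi\big(|u|^{p-1}u-\langle|u|^{p-1}u\rangle_x\big).
$$
By the Cauchy--Schwarz and Poincar\'e inequalities,
$$
\|v\|_{L^2(2B_x)}\lesssim\|u\|_{L^2(2B_x)},\qquad
\|v\|_{H^1(2B_x)}\lesssim\|\nabla u\|_{L^2(2B_x)}.
$$
Since $[\Delta,\chi]v=2\dive(v\nabla\chi)-v\Delta\chi$, it follows that
$$
\|z\|_2+\|f\|_{H^{-1}}\lesssim\|u\|_{L^2(2B_x)},\qquad
\|\nabla z\|_2+\|f\|_2\lesssim\|\nabla u\|_{L^2(2B_x)}.
$$
By interpolation, $\|z(t_0)\|_{\dot H^s}$ and $\|f\|_{L^2(I';H^{s-1/2})}$ are
bounded by the first two terms on the right of \eqref{E:osc}. Finally
$\|g\|_{r'}\lesssim\|u\|_{L^r(2B_x)}^p$, because $r'=r/p$. Lemma \ref{L:linear}
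now gives \eqref{E:osc}.

Inserting \eqref{E:young}, \eqref{E:whitney} and \eqref{E:double} in
\eqref{E:osc}, we obtain, uniformly in $x$,
\begin{equation}\label{E:osc2}
\|u-\langle u\rangle_x\|_{X(I',B_x)}\lesssim\Theta.
\end{equation}

At $x=0$ we have $\frac12\leq\delta(0)\leq\frac34$, and we can repeat the
argument with $z=\chi u$, $f=[\Delta,\chi]u$ and $g=-\chi|u|^{p-1}u$. The only
change is that $\|\nabla u\|_{L^2(2B_0)}$ is replaced by $\|u\|_{H^1(2B_0)}$.
The additional terms are controlled by $\Gamma$, since $N_0\geq1$ and
$N\geq1$. Thus $\|u\|_{X(I',B_0)}\lesssim\Theta$, and with \eqref{E:osc2},
\begin{equation}\label{E:top}
\|\langle u\rangle_0\|_{L^a(I')}\lesssim\Theta.
\end{equation}

\medskip
\noindent\emph{Step 3. The mean values.}
Fix $x$ with $|x|<\rho$. Starting from $x_0=x$, define a chain of points by
$$
x_{k+1}=x_k-\frac{\delta(x_k)}2\frac{x_k}{|x_k|}
\qquad\text{as long as }|x_k|>\frac{\delta(x_k)}2.
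$$
Each step multiplies $\delta$ by $9/8$. So we reach a point $x_{n-1}$ with
$|x_{n-1}|\leq\delta(x_{n-1})/2$, and we then set $x_n=0$. For every $k<n$, the
ball $B(x_k,\delta(x_k)/2)$ is contained in $B_{x_k}\cap B_{x_{k+1}}$. Applying
\eqref{E:osc2} at $x_k$ and at $x_{k+1}$, we get
$$
\delta(x_k)^{d/r}
\big\|\langle u\rangle_{x_k}-\langle u\rangle_{x_{k+1}}\big\|_{L^a(I')}
\lesssim\Theta.
$$
Together with \eqref{E:top}, this gives
$$
\delta(x)^{d/r}\|\langle u\rangle_x\|_{L^a(I')}
\lesssim\Theta\Big(1+\sum_{k<n}(8/9)^{kd/r}\Big)\lesssim\Theta.
$$
By \eqref{E:osc2} again, $\|u\|_{X(I',B_x)}\lesssim\Theta$.

\medskip
\noindent\emph{Step 4. End of the proof.}
Taking the supremum over $x$, we have shown that
$A(t)\leq C\Gamma^{1/2}+CA(t)^p$ for all $t\in I$. Recall that $A$ is
continuous, $A(t_0)=0$ and $p>1$. If $\eta_0$ is small enough, it follows that
$A(t_1)\leq2C\Gamma^{1/2}$. Since $\rho\geq2$, the unit ball is covered by a
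bounded number of balls $B_x$, and the proof is complete.
\end{proof}

\section{The blow-up set}\label{S:set}

From now on, $u$ is a solution which blows up at time $T$. Denote by $n(R)$ the
number of balls of $\BBB_R$ which meet $\SSS$. These balls cover $\SSS$. By
Proposition \ref{P:eps},
\begin{equation}\label{E:singular}
B\cap\SSS\neq\emptyset\Longrightarrow\Gamma([t_0,T),B)>\eta_0,
\end{equation}
for every $t_0<T$ and every admissible choice of $N_0$ and $N$. Furthermore, by
bounded overlap, for any interval $I$ starting at $t_0$,
\begin{equation}\label{E:sum}
\sum_{B\in\BBB_R}\Gamma(I,B)\lesssim N_0^{2s}+N_0^{2s-2}K(t_0)
+\frac1R\int_I\big(N^{2s+1}+N^{2s-1}K\big)dt.
\end{equation}
We also record two consequences of \eqref{E:H}. For small $\tau>0$,
\begin{equation}\label{E:dyadic}
\int_{T-2\tau}^{T-\tau}K\lesssim\tau^{1-2\beta},\qquad
\int_{T-\tau}^T\|\nabla u\|_2^\gamma\,dt\lesssim\tau^{1-\beta\gamma}
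\quad\text{if }0<\gamma\leq2,\ \beta\gamma<1.
\end{equation}
The second bound follows from the first by H\"older's inequality on dyadic
intervals.

\subsection{Behavior outside the blow-up set}

\begin{lemma}\label{L:outside}
Assume $\int_0^T\|\nabla u\|_2^{1+2s}dt<\infty$. Then $\SSS$ is nonempty and
compact. For every open set $O\supset\SSS$, the norm
$\|u\|_{X([0,T),\RR^d\setminus O)}$ is finite, and $u(t)$ converges in
$L^2(\RR^d\setminus O)$ as $t\to T$.
\end{lemma}

\begin{proof}
Take $R=1$, $I=[0,T)$, $N_0=1$ and $N(t)=1+\|\nabla u(t)\|_2$. Then the sum
\eqref{E:sum} is finite. Let $\Omega$ be the union of the balls $B\in\BBB_1$
with $\Gamma(I,B)\leq\eta_0$. These are all but finitely many of the balls, so
the complement of $\Omega$ is compact. Since $a,r\geq2$, Minkowski's inequality
and Proposition \ref{P:eps} give
$$
\|u\|^2_{X(I,\Omega)}
\leq\sum_{\Gamma(I,B)\leq\eta_0}\|u\|^2_{X(I,B)}<\infty.
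$$
Thus $\SSS$ is compact. If $O\supset\SSS$ is open, the compact set
$\RR^d\setminus(O\cup\Omega)$ is covered by finitely many balls on which the
$X$ norm is finite. Hence $\|u\|_{X(I,\RR^d\setminus O)}<\infty$. If $\SSS$
were empty we could take $O=\emptyset$, and $u$ would not blow up.

Now let $\chi$ be such that $1-\chi\in C_c^\infty(O)$ and $\chi=0$ near $\SSS$.
By what precedes, $\|u\|_{X(I,\supp\chi)}<\infty$. We have
\begin{equation}\label{E:chiu}
(i\partial_t+\Delta)(\chi u)=-\chi|u|^{p-1}u+[\Delta,\chi]u,
\end{equation}
and $[\Delta,\chi]u\in L^1(I;L^2)$ because $\int_0^T\|\nabla u\|_2<\infty$.
Divide $I$ into finitely many intervals on which the $X$ norm of $u$ over
$\supp\chi$ is small. The Strichartz estimates and \eqref{E:holder} show that
$\chi u\in L^q(I;L^r)$. The right-hand side of \eqref{E:chiu} is then in
$L^{q'}(I;L^{r'})+L^1(I;L^2)$, so $\chi u(t)$ converges in $L^2$.
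\end{proof}

If in addition $\SSS$ has Lebesgue measure zero, then Lemma \ref{L:outside} and
conservation of mass show that $u(t)$ has a weak limit $u^*$ in $L^2$, and that
\eqref{E:outside} holds.

\subsection{Counting the singular balls}

\begin{lemma}\label{L:count}
For all small $R>0$:
\begin{enumerate}
\item\label{I:c1}
$\displaystyle n(R)\lesssim R^{-2s}\int_{T-2R^2}^T(1+K)\,dt$;
\item\label{I:c2}
if \eqref{E:H} holds with $\frac12\leq\beta<\frac1{1+2s}$, then
$n(R)\lesssim R^{-\frac{2s\beta}{1-\beta}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{I:c1} Choose $t_0\in[T-2R^2,T-R^2]$ such that
$R^2K(t_0)\leq\int_{T-2R^2}^TK$, and take $N_0=N=1/R$. For every $\eps>0$ we
have the pointwise bound
$$
R^{-2}|u|^2\leq\eps R^{-2-\frac4{p-1}}+C_\eps|u|^r.
$$
Since $\frac4{p-1}=d-2s$ and $T-t_0\leq2R^2$, it follows that
$\Gamma([t_0,T),B)\leq C\eps+C_\eps\Gamma'(B)$, where
$$
\Gamma'(B)=R^{2-2s}\int_{3B}\big(|\nabla u(t_0)|^2+|u(t_0)|^r\big)
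+R^{-2s}\int_{t_0}^T\!\!\int_{3B}\big(|\nabla u|^2+|u|^r\big).
$$
Fix $\eps$ with $C\eps\leq\eta_0/2$. By \eqref{E:singular},
$\Gamma'(B)\gtrsim1$ for every ball $B\in\BBB_R$ which meets $\SSS$. Summing
over these balls and using \eqref{E:potential}, we get the claim.

\medskip
\eqref{I:c2} Define $\tau$ by $R=\tau^{1-\beta}$. By \eqref{E:dyadic}, there is
$t_0\in[T-\tau,T-\tau/2]$ with $K(t_0)\lesssim\tau^{-2\beta}$. Take
$N_0=\tau^{-\beta}$ and $N(t)=(T-t)^{-\beta}$. These are at least $1/R$ on
$[t_0,T)$, because $\beta\geq1/2$ and $\tau\leq1$. By \eqref{E:dyadic} and the
assumption $\beta(1+2s)<1$,
$$
\int_{t_0}^T\big(N^{2s+1}+N^{2s-1}K\big)dt
\lesssim\sum_{k\geq0}(2^{-k}\tau)^{1-\beta(1+2s)}\lesssim R\,\tau^{-2s\beta}.
$$
Hence \eqref{E:singular} and \eqref{E:sum} give
$n(R)\lesssim\tau^{-2s\beta}=R^{-2s\beta/(1-\beta)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:dimension}\eqref{I:D1}]
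The assumption $D(\beta)<1$ implies $\beta(1+2s)<1$. By \eqref{E:dyadic}, Lemma
\ref{L:outside} applies. If $\beta\geq1/2$, Lemma \ref{L:count}\eqref{I:c2}
gives $n(R)\lesssim R^{-D(\beta)}$. If $\beta<1/2$, the same bound follows from
Lemma \ref{L:count}\eqref{I:c1} and \eqref{E:dyadic} with $\gamma=2$. In
particular $\SSS$ has Lebesgue measure zero, and \eqref{E:outside} holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:dichotomy}\eqref{I:weak}]
Lemma \ref{L:outside} applies, since $1+2s\leq2$. By Lemma
\ref{L:count}\eqref{I:c1}, $R^{2s}n(R)\to0$ as $R\to0$. Thus
$\HHH^{2s}(\SSS)=0$, and \eqref{E:outside} holds. At the self-similar rate we
have $\int_{T-2R^2}^T(1+K)\lesssim R^{2s}$. Then $n(R)$ is bounded, and $\SSS$
is finite.

The convergence in $L^2(\RR^d)$ is classical (compare \cite{Me}), and we recall
the argument. Let $P_{>\lambda}$ be a smooth Fourier cutoff to
$|\xi|\gtrsim\lambda$. It is bounded on $L^r$ uniformly in $\lambda$, so
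$$
\Big|\frac d{dt}\|P_{>\lambda}u\|_2^2\Big|\lesssim\|u\|_r^r\lesssim1+K.
$$
The right-hand side is integrable. Hence
$\sup_{t<T}\|P_{>\lambda}u(t)\|_2\to0$ as $\lambda\to\infty$. Together with the
tightness in Lemma \ref{L:measure}, this shows that $\{u(t)\}_{t<T}$ is
relatively compact in $L^2$. The weak convergence to $u^*$ is therefore strong.
\end{proof}

\section{Concentration of mass}\label{S:mass}

In this section we prove Theorem \ref{T:dimension}\eqref{I:Dd}, which completes
the proof of Theorem \ref{T:main}. If $\beta<1/2$, then $\int_0^TK<\infty$, and
$\nu=0$ by Theorem \ref{T:dichotomy}. So we assume $\beta\geq1/2$.

When $D(\beta)\geq1$, we can no longer apply Proposition \ref{P:eps} on a fixed
ball up to time $T$. We apply it instead on dyadic time intervals, with
shrinking balls. Since $\beta<1$, \eqref{E:dyadic} gives
$\int_0^T\|\nabla u\|_2<\infty$. Let $\mu$ be the limit measure of Lemma
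\ref{L:measure}.

\medskip
\noindent\emph{Step 1. The exceptional set.}
Fix $\eps\in(0,1-\beta)$ so small that
$$
D_\eps:=\frac{2s\beta+\eps}{1-\beta-\eps}<d.
$$
Constants may now depend on $\eps$. For large integers $k$, let
$$
\tau_k=2^{-k},\qquad N_k=\tau_k^{-\beta},\qquad R_k=\tau_k^{1-\beta-\eps},
$$
so that $N_kR_k\geq1$ and $\tau_kN_k/R_k=\tau_k^\eps$. By \eqref{E:dyadic} we
can choose $t_k\in[T-2\tau_k,T-\tau_k]$ such that, with $I_k=[t_k,t_{k+1}]$,
\begin{equation}\label{E:tk}
K(t_k)\lesssim N_k^2,\qquad \int_{I_k}K\lesssim\tau_kN_k^2,\qquad
\int_{t_k}^T\|\nabla u\|_2\lesssim\tau_kN_k.
\end{equation}

Define $\Gamma(I_k,2B)$, for $B\in\BBB_{R_k}$, with both frequency parameters
in \eqref{E:Gamma} equal to $N_k$. As in \eqref{E:sum},
$$
\sum_{B\in\BBB_{R_k}}\Gamma(I_k,2B)
\lesssim N_k^{2s}\Big(1+\frac{\tau_kN_k}{R_k}\Big)\lesssim\tau_k^{-2s\beta}.
$$
Call $B$ \emph{good} if $\Gamma(I_k,2B)\leq\tau_k^\eps$, and \emph{bad}
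otherwise. There are at most $C\tau_k^{-2s\beta-\eps}=CR_k^{-D_\eps}$ bad
balls. Let
$$
E_k=\bigcup_{B\text{ bad}}3B,\qquad
Z_\eps=\bigcap_{k_0}\bigcup_{k\geq k_0}E_k.
$$
For every $\gamma>D_\eps$ the series $\sum_kR_k^{\gamma-D_\eps}$ converges.
Hence the Borel set $Z_\eps$ has Hausdorff dimension at most $D_\eps$. In
particular it has Lebesgue measure zero.

\medskip
\noindent\emph{Step 2. The evolution is almost free on the good balls.}
Let $w_k(t)=e^{i(t-t_k)\Delta}u(t_k)$, and let $\Omega_k$ be the union of the
good balls of $\BBB_{R_k}$. We claim that there is $c>0$ such that, for large
$k$,
\begin{equation}\label{E:free}
\sup_{t\in I_k}\|u(t)-w_k(t)\|_{L^2(\Omega_k)}\lesssim\tau_k^c.
\end{equation}

Let $B$ be good. By Proposition \ref{P:eps},
$\|u\|_{X(I_k,2B)}\lesssim\tau_k^{\eps/2}$. Let $\chi$ be the translate and
dilate of $\chi_0$ which equals $1$ on $B$ and is supported in $2B$, and put
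$$
\ell_B=\int_{I_k}\Big(\|[\Delta,\chi]u\|_2+\|[\Delta,\chi]w_k\|_2\Big)dt.
$$
For large $k$, the Strichartz estimates applied to \eqref{E:chiu}, together
with \eqref{E:holder}, give
$$
\|\chi u\|_{L^q(I_k;L^r)}\lesssim\|u(t_k)\|_{L^2(2B)}+\ell_B.
$$
The function $\chi(u-w_k)$ vanishes at $t_k$, and it solves the free equation
with source $-\chi|u|^{p-1}u+[\Delta,\chi](u-w_k)$. Using the Strichartz
estimates and \eqref{E:holder} again, we get
\begin{equation}\label{E:oneball}
\sup_{t\in I_k}\|u(t)-w_k(t)\|_{L^2(B)}
\lesssim\tau_k^{\eps(p-1)/2}\|u(t_k)\|_{L^2(2B)}+\ell_B.
\end{equation}
By Minkowski's inequality, bounded overlap and \eqref{E:tk},
$$
\Big(\sum_B\ell_B^2\Big)^{1/2}
\lesssim\int_{I_k}\Big(\frac{\|\nabla u\|_2+\|\nabla w_k\|_2}{R_k}
+\frac1{R_k^2}\Big)dt\lesssim\frac{\tau_kN_k}{R_k}=\tau_k^\eps.
$$
Summing the squares of \eqref{E:oneball}, we obtain \eqref{E:free} with
$c=\eps\min(1,\frac{p-1}2)$.

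\medskip
\noindent\emph{Step 3. Convergence outside the exceptional set.}
Say that a compact set $Y$ is \emph{admissible} if $Y\cap E_k=\emptyset$ for
all large $k$. Fix a nonempty admissible set $Y$, and let
$Y_k=\{x:\dist(x,Y)<R_k\}$. If a ball $B\in\BBB_{R_k}$ meets $Y_k$, then $3B$
meets $Y$. Hence $Y_k\subset\Omega_k$ for large $k$. Choose Lipschitz functions
$0\leq\phi_k\leq1$, equal to $1$ on $Y_{k+1}$ and to $0$ outside $Y_k$, with
$|\nabla\phi_k|\leq(R_k-R_{k+1})^{-1}\lesssim R_k^{-1}$.

Let $j$ be large, $k\geq j$ and $t\in I_k$. The function $w_k-w_j$ is a free
wave, with $\|\nabla(w_k-w_j)\|_2\lesssim N_k$ and $w_k(t_k)=u(t_k)$. By
\eqref{E:free} and \eqref{E:transport},
\begin{align*}
\|u(t)-w_j(t)\|_{L^2(Y_{k+1})}
&\leq\|u(t)-w_k(t)\|_{L^2(\Omega_k)}+\|\phi_k(w_k-w_j)(t)\|_2\\
&\leq\|u(t_k)-w_j(t_k)\|_{L^2(Y_k)}+C\tau_k^c.
\end{align*}
Since $u(t_j)=w_j(t_j)$, induction on $k$ gives
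\begin{equation}\label{E:cauchy}
\forall k\geq j,\ \forall t\in I_k,\quad
\|u(t)-w_j(t)\|_{L^2(Y_{k+1})}\leq C\tau_j^c,
\end{equation}
with $C$ independent of $j$ and $k$. Each $w_j$ is continuous in $L^2$ up to
time $T$. Thus \eqref{E:cauchy} shows that $u(t)$ converges in $L^2(Y)$ as
$t\to T$.

The complement of $Z_\eps$ is the increasing union of the closed sets
$\RR^d\setminus\bigcup_{k\geq k_0}E_k$. It is therefore an increasing countable
union of admissible sets. Since $Z_\eps$ has Lebesgue measure zero and $u$ is
bounded in $L^2$, it follows that $u(t)$ converges weakly in $L^2$ to some
$u^*$. By Lemma \ref{L:measure}, $u$ has the mass decomposition $(u^*,\nu)$,
with $\nu=\mu-|u^*|^2dx\geq0$.

\medskip
\noindent\emph{Step 4. End of the proof.}
We show that $\nu(Y)=0$ for every admissible $Y$. Let $k>j$, with $j$ large. By
\eqref{E:transport} and \eqref{E:tk}, and then by \eqref{E:cauchy} at time
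$t_k\in I_{k-1}$,
\begin{align*}
\mu(Y)^{1/2}\leq\lim_{t\to T}\|\phi_ku(t)\|_2
&\leq\|u(t_k)\|_{L^2(Y_k)}+C\tau_k^\eps\\
&\leq\|w_j(t_k)\|_{L^2(Y_k)}+C\tau_j^c+C\tau_k^\eps.
\end{align*}
As $k\to\infty$, the sets $Y_k$ decrease to $Y$, and $w_j(t_k)\to w_j(T)$ in
$L^2$. Using \eqref{E:cauchy} once more,
$$
\mu(Y)^{1/2}\leq\|w_j(T)\|_{L^2(Y)}+C\tau_j^c
\leq\|u^*\|_{L^2(Y)}+2C\tau_j^c.
$$
Letting $j\to\infty$, we get $\nu(Y)=0$.

Hence $\nu$ is carried by $Z_\eps$, for every small $\eps$. It is then carried
by the intersection of the sets $Z_{1/n}$ over all large integers $n$. This
Borel set has Hausdorff dimension at most $\lim_{\eps\to0}D_\eps=D(\beta)$.
\qed

\appendix

\section{Proof of Lemma \ref{L:linear}}\label{A:linear}

We estimate the three terms in Duhamel's formula.

\medskip
\noindent\emph{The initial data.}
Let $\tilde r$ be defined by $\frac d{\tilde r}=\frac dr+s$. By \eqref{E:X} and
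\eqref{E:exponents}, $(a,\tilde r)$ is an admissible pair with $a>2$. The
Sobolev and Strichartz inequalities give
\begin{equation}\label{E:homogeneous}
\|e^{it\Delta}\psi\|_{X(\RR,\RR^d)}\lesssim\|\psi\|_{\dot H^s}.
\end{equation}

\medskip
\noindent\emph{The source $g$.}
This estimate is due to Cazenave and Weissler \cite{CW}. We have
$\|e^{it\Delta}\|_{L^{r'}\to L^r}\lesssim|t|^{-2/q}$, with $0<2/q<1$. By
\eqref{E:exponents}, $1+\frac1a=\frac pa+\frac2q$ and $\frac pa<1$. The
Hardy--Littlewood--Sobolev inequality in time gives the required bound.

\medskip
\noindent\emph{The source $f$.}
Fix $\zeta\in C_c^\infty(\RR^d)$ equal to $1$ on a neighborhood of the closure
of $B(0,2)$. We first show that
\begin{equation}\label{E:smoothing}
\|\zeta e^{it\Delta}\psi\|_{L^2(\RR;H^{1/2-s})}\lesssim\|\psi\|_{\dot H^{-s}}.
\end{equation}
Recall the local smoothing estimate \cite{KPV}: for every ball $B$,
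$$
\big\||\nabla|^{1/2}e^{it\Delta}\psi\big\|_{L^2(B\times\RR)}\leq C_B\|\psi\|_2.
$$
It shows that $\psi\mapsto\zeta e^{it\Delta}P_{>1}\psi$ maps $H^{-1/2}$ to
$L^2(\RR;L^2)$, and $H^{1/2}$ to $L^2(\RR;H^1)$. By interpolation,
\eqref{E:smoothing} holds for $P_{>1}\psi$. For the low frequencies, polar
coordinates and Plancherel's theorem in $t$ give, for every $x$ and every
multi-index $\gamma$ with $|\gamma|\leq1$,
$$
\int_\RR\big|\partial^\gamma e^{it\Delta}(1-P_{>1})\psi(x)\big|^2dt
\lesssim\int_{|\xi|\lesssim1}|\xi|^{d-2}|\widehat\psi(\xi)|^2d\xi
\lesssim\|\psi\|_{\dot H^{-s}}^2,
$$
where we used $d\geq2$. Integrating over $x\in\supp\zeta$ completes the proof
of \eqref{E:smoothing}.

By duality and \eqref{E:homogeneous}, the operator
$$
f\mapsto\int_Ie^{i(t-t')\Delta}\zeta f(t')\,dt'
$$
is bounded from $L^2(I;H^{s-1/2})$ to $X(I,\RR^d)$, uniformly in $I$. Since
$a>2$, the Christ--Kiselev lemma \cite{CK} gives the same bound for the
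integral over $t'<t$. As $\zeta f=f$, the lemma follows. \qed

\end{document}
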